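\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ot}{\widetilde O}
\newcommand{\mca}[1]{\mathcal{#1}}
\newcommand{\htop}{h_{\rm top}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Leb}{Leb}

\title{Continuity of entropy and growth of periodic orbits for contactomorphisms in dimension three}
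\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that topological entropy is continuous on the group of smooth coorientation-preserving contactomorphisms of every closed contact three-manifold. Every ergodic measure of positive entropy is approximated by a horseshoe after a $C^\infty$-small contact perturbation. Hence a $C^\infty$-generic contactomorphism has horseshoes carrying almost all of its entropy, and its periodic orbits grow at least at the rate given by the entropy. No partial hyperbolicity is assumed. The difficulty is a zero Lyapunov exponent transverse to the contact planes. We show that nonintegrability lets one steer orbits in this direction at an exponential rate, by a sum-product estimate for the stable and unstable conditional measures.
\end{abstract}
\tableofcontents

\section{Introduction}

On a closed surface, entropy forces periodic orbits. Katok proved that the topological entropy of a smooth surface diffeomorphism is the supremum of the entropies of its horseshoes~\cite{Katok1980,KH}. It therefore bounds the growth rate of periodic orbits from below and, by the theorems of Yomdin and Newhouse~\cite{Yomdin,Newhouse}, depends continuously on the map. These statements all fail in dimension three, where a measure of positive entropy may have a zero Lyapunov exponent. For instance, consider $(w,z)\mapsto(\phi_z(w),\psi(z))$ on $S^2\times S^1$. Let the fixed points of $\psi$ be a sink, a source and a saddle-node, and let $\phi_z$ be the identity over the first two and have a horseshoe over the third. A small perturbation removes the saddle-node and all of the entropy.

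For contactomorphisms, the relation between entropy and orbit counts has recently been studied by Gong and Hu~\cite{GongHu}. Starting from Chaidez's contact blender~\cite{Chaidez}, they find a $C^1$-open set of partially hyperbolic contactomorphisms in which periodic orbits generically grow faster than any prescribed sequence. Under suitable Floer hypotheses, they also bound a barcode entropy from above by $\htop$. One would like to know what positive entropy implies for an arbitrary contactomorphism. In Hamiltonian surface dynamics Katok's theorem supplies the answer, and it is the dynamical input for the equality of barcode entropy and topological entropy~\cite{CGG}.

We establish a contact counterpart of Katok's theorem in dimension three. It holds in the $C^\infty$ topology, on every closed cooriented contact three-manifold and in every contact isotopy class.

\medskip\noindent\textbf{Continuity of topological entropy}

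Let $(M,\xi)$ be a closed cooriented contact three-manifold, and fix a smooth contact form $\alpha$ defining $\xi$. Write $\Cont^k(M,\xi)$ for the coorientation-preserving $C^k$ contactomorphisms with the $C^k$ topology. The \emph{conformal factor} $\kappa_f>0$ of such a map is defined by $f^*\alpha=\kappa_f\alpha$.

\begin{theorem}\label{thm:continuity}
For every $f\in\Cont^\infty(M,\xi)$ and $\eta>0$, all $g\in\Cont^1(M,\xi)$ sufficiently $C^1$-close to $f$ satisfy
\[
\htop(g)>\htop(f)-\eta .
\]
Consequently, $\htop$ is continuous on $\Cont^\infty(M,\xi)$.
\end{theorem}

The example above shows that the contact condition is needed. Its lift to the cosphere bundle of $S^2\times S^1$ shows that the theorem is false for contact manifolds of dimension five.

\medskip\noindent\textbf{Horseshoes and the growth of periodic orbits}

A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set. A contactomorphism of positive entropy need not have one. Indeed, for all but countably many $t$, the time-$t$ map of the geodesic flow of a closed hyperbolic surface has no periodic point. Our second theorem, a $C^\infty$ closing lemma for measures of positive entropy, shows that a small perturbation always produces horseshoes.

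\begin{theorem}\label{thm:horseshoe}
Let $f\in\Cont^\infty(M,\xi)$, and let $\mu$ be an ergodic invariant probability measure with $h_\mu(f)>0$. Let $\eta>0$, let $\mca V$ be a $C^\infty$-neighborhood of $f$ in $\Cont^\infty(M,\xi)$, and let $\mca W$ be a weak-$*$ neighborhood of $\mu$. Then some $g\in\mca V$ has a horseshoe of entropy greater than $h_\mu(f)-\eta$, all of whose invariant probability measures belong to $\mca W$.
\end{theorem}

As in~\cite{GongHu}, let $O_n(f)$ be the number of periodic orbits of least period $n$. Let $h_{\rm hyp}(f)$ be the supremum of the entropies of the horseshoes of $f$, or zero if there are none.

\begin{theorem}\label{thm:generic}
There is a residual subset $\mca R\subset\Cont^\infty(M,\xi)$ such that
\[
\limsup_{n\to\infty}\frac1n\log\max\{1,O_n(f)\}\ \ge\ h_{\rm hyp}(f)=\htop(f)
\qquad(f\in\mca R).
\]
\end{theorem}

The construction also gives information about the unperturbed map. Herman found a minimal analytic diffeomorphism of positive entropy in dimension four~\cite{Herman}. There is no such contactomorphism in dimension three.

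\begin{corollary}\label{cor:minimal}
If $f\in\Cont^\infty(M,\xi)$ has positive topological entropy, then $f$ is neither minimal nor uniquely ergodic.
\end{corollary}

A zero exponent has previously been handled when it is the flow direction~\cite{LianYoung}, and under partial hyperbolicity with one-dimensional center. In the latter setting Gan and Shi proved the $C^r$ closing lemma~\cite{GanShi}, while nonhyperbolic measures were approximated by horseshoes in~\cite{DGS,YangZhang} using blenders and minimality of the strong foliations. Here there is neither a flow nor a dominated splitting. We make no claim about measures of zero entropy, and we do not prove a lower bound for barcode entropy.

\medskip\noindent\textbf{The neutral direction and the steering mechanism}

An ergodic measure of positive entropy is either hyperbolic, and then Katok's theorem applies, or has exponents $-\lambda,0,\lambda$. In the second case the neutral direction is transverse to $\xi$. Closing an orbit at a return to a Pesin set leaves a gap in that direction. The gap does not decay, and it may later exceed the size of the Pesin charts.

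We make it decay by choosing the itinerary. Suppose that $p$ lies on the stable curve of $p'$ at distance $y$, and $p''$ on its unstable curve at distance $x$. These curves are Legendrian, so switching from the orbit of $p$ to that of $p''$ changes the gap by approximately $xy$. This is the temporal distance formula familiar from contact Anosov flows~\cite{KatokBurns,Liverani}. Positive entropy gives many choices of $x$ and $y$, even among orbits that rejoin a given reference orbit at both ends of a time window. A bounded number of products $xy$ then suffices to turn a gap $t$ into one of size $|t|^{1+\theta}$, in time $O(\log1/|t|)$. The resulting exponential decay beats the subexponential loss in Pesin theory. The covering property involved plays the role of a blender~\cite{BonattiDiaz}, but it is derived from the measure alone.

Cancellation produced by temporal distance is the basis of Dolgopyat's method~\cite{Dolgopyat}; see also~\cite{DyatlovJin}. We obtain Fourier decay from additive flattening, as in Bourgain's work~\cite{Bourgain}. Our flattening lemma adapts Hochman's use of the Berry--Esseen theorem~\cite{Hochman} and is related to results in~\cite{RossiShmerkin,Khalil}. We prove these estimates in full, because we need constants that do not deteriorate with the scale.

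\medskip\noindent\textbf{Outlines}

Section~\ref{sec:prelim} collects the ergodic theory that we use. Section~\ref{sec:contact} follows Legendrian curves along pseudo-orbits, and Section~\ref{sec:sums} proves the sum-product statements on the real line. They are combined in Section~\ref{sec:steering} to contract the neutral gap. Section~\ref{sec:loops} closes typical orbit segments with exponentially small errors, and Section~\ref{sec:proofs} deduces the theorems.

\section{Preliminaries}\label{sec:prelim}

Fix a complex structure $J$ on $\xi$ compatible with $\D\alpha$, and a Riemannian metric restricting to $\D\alpha(\cdot,J\cdot)$ on $\xi$. Tangent vectors at different points are compared through a fixed embedding of $M$ in Euclidean space.

\subsection{Lyapunov exponents of contactomorphisms}

\begin{lemma}\label{lem:exponents}
Let $\mu$ be an ergodic measure of positive entropy for $f\in\Cont^\infty(M,\xi)$. The exponents of $Df|_\xi$ satisfy $\lambda_1>0>\lambda_2$, and the third exponent is $\lambda_1+\lambda_2=\int\log\kappa_f\,\D\mu$. In particular, $\mu$ is hyperbolic unless this integral vanishes.
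\end{lemma}
\begin{proof}
The derivative multiplies both $\alpha$ and the area form $\D\alpha|_\xi$ by $\kappa_f$, which gives the identity. Ruelle's inequality~\cite{Ruelle}, applied to $f$ and $f^{-1}$, shows that both signs occur among $\lambda_1$, $\lambda_2$ and $\lambda_1+\lambda_2$.
\end{proof}

We call $\mu$ \emph{neutral} if $\int\log\kappa_f\,\D\mu=0$.

\subsection{Results from entropy theory}

Let $f$ be a smooth diffeomorphism of a closed manifold and $\mu$ an ergodic measure of entropy $h>0$. Besides the variational principle, we use the following results.
\begin{enumerate}[(E1)]
\item If $\mu$ is hyperbolic, then for every $\eta>0$ and weak-$*$ neighborhood $\mca W$ of $\mu$ there is a horseshoe of entropy greater than $h-\eta$ whose invariant probability measures all lie in $\mca W$; see~\cite{Katok1980} and~\cite[Theorem~3.3]{ACW}. A horseshoe persists with the same entropy under $C^1$-small perturbations, and its entropy is the upper growth rate of its periodic orbits~\cite{KH}.
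\item Topological entropy is upper semicontinuous in the $C^\infty$ topology~\cite{Yomdin,Newhouse}.
\item Given $\eta,c>0$, there is $\varepsilon>0$ such that, for large $m$, every set of measure at least $c$ contains an $(m,\varepsilon)$-separated set with at least $e^{(h-\eta)m}$ points~\cite{Katok1980,BrinKatok}.
\item Let $R_m(p,\varepsilon)$ be the first return time of $p$ to its Bowen ball of length $m$ and radius $\varepsilon$. Then $\lim_{\varepsilon\to0}\liminf_{m}\frac1m\log R_m(p,\varepsilon)=h$ almost everywhere~\cite{Varandas}.
\end{enumerate}
A ball of radius $2e^{-\gamma N}$ lies in a Bowen ball of length proportional to $N$. Hence (E4), applied to $f$ and $f^{-1}$, gives
\begin{equation}\label{eq:no-return}
\mu\{p:\ d(f^ip,p)\le 2e^{-\gamma N}\text{ for some }0<|i|\le N\}\longrightarrow0
\qquad(N\to\infty)
\end{equation}
for every $\gamma>0$.

\subsection{Affine parameters and leafwise measures}\label{sec:leafwise}

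Until the end of Section~\ref{sec:loops}, fix $f\in\Cont^\infty(M,\xi)$ and a neutral ergodic measure $\mu$ of entropy $h>0$. Its exponents on $\xi$ are $\pm\lambda$, with $\lambda>0$. We work on an invariant set of full measure on which all almost-everywhere statements below hold.

Choose measurable vectors $e^u(p),e^s(p)\in\xi_p$ spanning the Oseledets lines, with $|e^u|=1$ and $\D\alpha(e^u,e^s)=1$. Then
\[
Df\,e^u(p)=a(p)e^u(fp),\qquad Df\,e^s(p)=b(p)e^s(fp),\qquad ab=\kappa_f .
\]
Let $A$ bound $\bigl|\log|a|\bigr|$ and $\bigl|\log|b|\bigr|$. Write $a^{(i)}(p)$, $b^{(i)}(p)$ and $\kappa^{(i)}(p)$ for the products of $a$, $b$ and $\kappa_f$ over $p,\dots,f^{i-1}p$.

The unstable curves have \emph{affine parameters}~\cite{KalininKatok,KalininSadovskaya}. These are smooth parametrizations $\Phi^u_p:\R\to W^u(p)$, measurable in $p$, such that
\[
\Phi^u_p(0)=p,\qquad(\Phi^u_p)'(0)=e^u(p),\qquad f(\Phi^u_p(x))=\Phi^u_{fp}(a(p)x),
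\]
and any two parametrizations of the same curve differ by an affine map.

There is a measurable partition $\mca P^u$, refined by $f^{-1}\mca P^u$, whose atom $\mca P^u(p)$ is a relatively compact neighborhood of $p$ in $W^u(p)$~\cite{LedrappierStrelcyn}. It satisfies $H_\mu(f^{-1}\mca P^u\mid\mca P^u)=h$~\cite{LedrappierYoung}. Its conditional measures, read in the parameter $\Phi_p^u$, extend to locally finite \emph{leafwise measures} $\mu^u_p$ on $\R$. Each is defined up to a scalar and has $0$ in its support, and multiplication by $a(p)$ sends $\mu^u_p$ to a multiple of $\mu^u_{fp}$; see, for example,~\cite{BRH}. We define $\Phi^s_p$, $\mca P^s$ and $\mu^s_p$ in the same way for $f^{-1}$, with $(\Phi^s_p)'(0)=e^s(p)$.

Let $K(p)$ be the least integer $K\ge2$ such that, for both $\sigma=u$ and $\sigma=s$,
\begin{itemize}
\item $\Phi^\sigma_p$ has $C^2$ norm at most $K$ on $[-1/K,1/K]$ and maps this interval into $\mca P^\sigma(p)$;
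\item $1/K\le|(\Phi^\sigma_p)'|\le K$ on the preimage of $\mca P^\sigma(p)$.
\end{itemize}

\begin{lemma}\label{lem:pesin}
For almost every $p$, the curves $W^u(p)$ and $W^s(p)$ are Legendrian, $\mu^u_p(\{0\})=\mu^s_p(\{0\})=0$, and $\log K(f^ip)=o(i)$ as $i\to\infty$.
\end{lemma}
\begin{proof}
A vector $v$ tangent to $W^s(p)$ contracts exponentially. On the other hand, $\alpha(Df^iv)=\kappa^{(i)}\alpha(v)$, and $\log\kappa^{(i)}=o(i)$ on $W^s(p)$. Hence $\alpha(v)=0$.

By Birkhoff's theorem and the entropy formula above, the conditional measure of $(f^{-i}\mca P^u)(p)$ in $\mca P^u(p)$ is $e^{-hi+o(i)}$. So $p$ is not an atom. Time reversal gives the other two statements.

Choose $K_0$ with $\mu\{K\le K_0\}>0$. There are visits to this set within $j=o(i)$ steps both before and after time $i$. By equivariance of the parameters and monotonicity of the partitions, each condition defining $K$ passes to $f^ip$ from one of these two visits, with a loss $e^{O(j)}$.
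\end{proof}

\section{Contact lemmas}\label{sec:contact}

\noindent\textbf{Asymptotic notation.}
Our estimates involve a scale $r\to0$. We write $X\lesssim Y$, or $X=\Ot(Y)$, if $|X|\le r^{-o(1)}Y$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The function $o(1)$ may depend on fixed constants and on the corresponding functions in the hypotheses. It never depends on the points, curves or times under consideration. Statements containing this notation are asserted for all sufficiently small $r$.

\subsection{Framed Darboux charts}

Equip $\R^3$ with $\alpha_0=\D z-y\,\D x$, and trivialize $\ker\alpha_0$ by $(\partial_x+y\partial_z,\partial_y)$. The translations
\begin{equation}\label{eq:translation}
\mca T_{(x_0,y_0,z_0)}(x,y,z)=(x+x_0,\ y+y_0,\ z+z_0+y_0x)
\end{equation}
preserve both the form and the trivialization. Put $H(\rho)=\{|x|,|y|\le\rho,\ |z|\le\rho^2\}$.

A \emph{frame} is a triple $\fp=(p,e_1,e_2)$ with $e_1,e_2\in\xi_p$ and $\D\alpha(e_1,e_2)=1$. Its \emph{size} is $|e_1|+|e_2|$. Frames form a six-dimensional manifold. To each frame we attach a chart $\Theta_\fp$ with
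\[
\Theta_\fp^*\alpha_0=\alpha,\qquad\Theta_\fp(p)=0,\qquad D\Theta_\fp e_1=\partial_x,\qquad D\Theta_\fp e_2=\partial_y .
\]
To obtain it, take a chart from a fixed finite Darboux atlas for $\alpha$ and compose it with a translation and with the lift of a linear symplectic map of the $(x,y)$-plane. This lift adds a quadratic form in $(x,y)$ to $z$. Thus, for frames of size $\Ot(1)$, the chart and its inverse are defined on balls of radius $\approx1$ and have $C^k$ norm $\Ot(1)$ for each fixed $k$.

\begin{lemma}\label{lem:taylor}
Let $F$ be a contact embedding of a ball of radius $\approx1$ about $0$, with $F(0)=0$ and $\|F\|_{C^3}\lesssim1$. Suppose that $DF(0)|_{\ker\alpha_0}=\diag(a,b)+\Ot(\delta)$, where $0\le\delta\le1$. For $\rho\le r^{1/2}$, we have on $H(\rho)$
\[
F(x,y,z)=(ax,by,abz)+(\delta+\rho)\bigl(\Ot(\rho),\Ot(\rho),\Ot(\rho^2)\bigr),\qquad
DF|_{\ker\alpha_0}=\diag(a,b)+\Ot(\delta+\rho).
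\]
\end{lemma}
\begin{proof}
Write $F=(X,Y,Z)$ and $F^*\alpha_0=\kappa\alpha_0$. Only the estimate for $Z$ requires more than Taylor's formula. The contact equation gives
\[
Z_x=YX_x-\kappa y,\qquad Z_y=YX_y,\qquad Z_z=YX_z+\kappa .
\]
At the origin $\kappa=X_xY_y-X_yY_x$. So there $Z_x=Z_y=0$ and $Z_z=ab+\Ot(\delta)$, while $Z_{xx}=Y_xX_x$, $Z_{xy}=Y_xX_y$ and $Z_{yy}=Y_yX_y$ are $\Ot(\delta)$. The remaining Taylor terms are $\Ot(\rho^3)$ on $H(\rho)$.
\end{proof}

A \emph{Legendrian graph at $\fp$ over $[-R,R]$} is a $C^1$ curve whose image under $\Theta_\fp$ is
\[
\Bigl\{\Bigl(x,\ \varphi(x),\ t+\int_0^x\varphi\Bigr):|x|\le R\Bigr\}.
\]
We call $t$ its \emph{height}. The graph is \emph{$r$-flat} if $R=r$, $|\varphi|\le r$ and $|\varphi'|\le r^{1/2}$. It is \emph{$r$-admissible} if moreover $|t|\le r^2$.

\subsection{Passage along a chain of frames}

\begin{definition}\label{def:chain}
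An \emph{$r$-chain} consists of frames $\fp_i=(p_i,e_{1,i},e_{2,i})$, $0\le i\le m$, and real numbers $a_i,b_i$, $0\le i<m$, with the following properties.
\begin{enumerate}[(i)]
\item The length $m$ and the sizes of the frames are $\Ot(1)$, and $e^{-\lambda m}\le r$.
\item The triple $(fp_i,Df\,e_{1,i},Df\,e_{2,i})$ is within $\Ot(r^4)$ of $(p_{i+1},a_ie_{1,i+1},b_ie_{2,i+1})$.
\item For $i<j$, we have $|a_i\cdots a_{j-1}|\approx e^{\lambda(j-i)}$ and $|b_i\cdots b_{j-1}|\approx e^{-\lambda(j-i)}$.
\end{enumerate}
Its \emph{multiplier} is $\prod_ia_ib_i$.
\end{definition}

By (ii), $a_ib_i=\kappa_f(p_i)+\Ot(r^4)$. Moving some of the frames by $\Ot(r^4)$ produces another $r$-chain.

\begin{lemma}[Passage]\label{lem:passage}
Consider an $r$-chain with multiplier $\kappa$, a number $R\approx r$, and $g\in\Cont^1(M,\xi)$ with $d_{C^1}(g,f)\le r^4$. Let $\Gamma$ be a Legendrian graph at $\fp_0$ over $[-r^{3/2},r^{3/2}]$ with $\varphi\lesssim r$, with $|\varphi'|\le r^c$ for a fixed $c>0$, and with height $t\lesssim r^2$. Then $\Gamma$ has a compact subarc $\Gamma'$ with the following properties.
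\begin{enumerate}[(i)]
\item The image $g^m\Gamma'$ is a Legendrian graph at $\fp_m$ over $[-R,R]$, of height $\kappa t+\Ot(r^{5/2})$, whose defining function satisfies
\begin{equation}\label{eq:output}
|\varphi|\le r^{1.7},\qquad|\varphi'|\le r^{0.8}.
\end{equation}
\item For $p\in\Gamma'$, a unit vector $v\in T_p\Gamma'$ and $0\le i\le m$,
\[
d(g^ip,p_i)\lesssim r^{0.9},\qquad|Dg^iv|\approx e^{\lambda i},\qquad
\log\kappa_{g^i}(p)=\sum_{j<i}\log(a_jb_j)+\Ot(r^{0.9}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Up to an error $\Ot(r^4)$ in $C^1$, Lemma~\ref{lem:taylor} applies to $\Theta_{\fp_{i+1}}\circ g\circ\Theta_{\fp_i}^{-1}$. Consider an orbit of a point of $\Gamma$, with coordinates $(x_i,y_i,z_i)$, and let $\sigma_i=\D y/\D x$ be the slope of the image curve there. As long as the orbit stays in $H(r^{0.9})$ and $|\sigma_i|\le1$, we have
\[
\begin{aligned}
x_{i+1}&=a_ix_i+\Ot(r^{1.8}),&\qquad y_{i+1}&=b_iy_i+\Ot(r^{1.8}),\\
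z_{i+1}&=a_ib_iz_i+\Ot(r^{2.7}),&\sigma_{i+1}&=(b_i/a_i)\sigma_i+\Ot(r^{0.9}).
\end{aligned}
\]
The $x$-component of a tangent vector is multiplied by $a_i(1+\Ot(r^{0.9}))$. Since $z_0=t+\Ot(r^{5/2})$, summation gives
\begin{equation}\label{eq:passage-sum}
y_i\lesssim re^{-\lambda i}+r^{1.8},\qquad
z_i=t\prod_{j<i}a_jb_j+\Ot(r^{5/2}),\qquad
\sigma_i\lesssim r^ce^{-2\lambda i}+r^{0.9}.
\end{equation}
Thus the conditions on $y_i$, $z_i$ and $\sigma_i$ persist for as long as $|x_i|\le r^{0.9}$.

Put $R_m=R$ and $R_i=(R_{i+1}+r^{1.7})/|a_i|$. Then $R_i\lesssim re^{-\lambda(m-i)}+r^{1.7}$, so $R_i\le r^{0.9}$ and $R_0\le r^{3/2}$. Restrict $\Gamma$ to $[-R_0,R_0]$. Inductively, the image of the graph over $[-R_i,R_i]$ contains a graph over $[-R_{i+1},R_{i+1}]$. Let $\Gamma'$ be the preimage of the last graph. Then (i) follows from~\eqref{eq:passage-sum}. Part (ii) follows by multiplying the one-step estimates for tangent vectors and for $\kappa_g$, since $m\lesssim1$.
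\end{proof}

A graph over $[-r,r]$ satisfying~\eqref{eq:output} restricts to an $r'$-flat graph whenever $r^{3/2}\le r'\le r$.

\subsection{Switching between nearby frames}

The next lemma is the source of all control over the neutral direction.

\begin{lemma}[Switching]\label{lem:switch}
Fix $\theta_0\in(0,1/10]$. Let $\fp,\fp',\fp''$ be frames of size $\Ot(1)$ at points $p,p',p''$. Assume that they agree within $\Ot(r^{\theta_0})$, up to replacing $(e_1,e_2)$ by $(-e_1,-e_2)$. Suppose that, for some $x_0,y_0\lesssim r$,
\[
\Theta_{\fp'}(p)=(0,y_0,0),\qquad\Theta_{\fp'}(p'')=(x_0,0,0),
\]
up to errors $(\Ot(r^2),\Ot(r^2),\Ot(r^3))$. Let $\Gamma$ be a Legendrian graph at $\fp$ over $|x|\le2|x_0|+r$ that satisfies~\eqref{eq:output} and has height $t\lesssim r^2$. Then $\Gamma$ contains a Legendrian graph at $\fp''$ over $[-r^{3/2},r^{3/2}]$ with $\varphi\lesssim r$, with $\varphi'\lesssim r^{\theta_0}$, and with height
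\[
t+x_0y_0+\Ot(r^{2+\theta_0}).
\]
\end{lemma}
\begin{proof}
The map $(x,y,z)\mapsto(-x,-y,z)$ preserves $\alpha_0$ and heights, so we may ignore the signs. We have $\Theta_{\fp'}\circ\Theta_\fp^{-1}=\mca T_{\Theta_{\fp'}(p)}\circ F$, where $F$ and $F^{-1}$ satisfy the hypotheses of Lemma~\ref{lem:taylor} with $a=b=1$ and $\delta=r^{\theta_0}$. The same holds for $\fp''$. By~\eqref{eq:translation}, on a box $H(\rho)$ with $\rho\approx r$ containing the graph,
\[
\Theta_{\fp''}\circ\Theta_\fp^{-1}(x,y,z)=(x-x_0,\ y+y_0,\ z+y_0x)+r^{\theta_0}\bigl(\Ot(r),\Ot(r),\Ot(r^2)\bigr).
\]
The derivative on the contact planes is the identity up to $\Ot(r^{\theta_0})$. This gives a graph with the stated bounds. Its first coordinate vanishes at $x=x_0+\Ot(r^{1+\theta_0})$, and $z=t+\Ot(r^{2.7})$ throughout $\Gamma$. The formula for the height follows.
\end{proof}

\section{Sums of products on the real line}\label{sec:sums}

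This section contains no dynamics. For a probability measure $\rho$ on $\R$, let $\rho^{[\ell]}$ be the law of $x_1+\dots+x_\ell-x_{\ell+1}-\dots-x_{2\ell}$, where the $x_i$ are independent with law $\rho$. Its Fourier transform is $|\hat\rho|^{2\ell}$.

\begin{definition}
A Borel set $X\subset[-1,1]$ is \emph{$(C,\ell,\delta)$-rich} if
\begin{enumerate}[(R1)]
\item it contains $0$, a point $\ge1/C$ and a point $\le-1/C$;
\item it carries a probability measure $\rho$ such that $\rho^{[\ell]}(I)\le C|I|^{4/5}$ for every interval $I$ of length at least $\delta$.
\end{enumerate}
\end{definition}

\subsection{Covering an interval}

\begin{proposition}\label{prop:cover}
Given $C$ and $\ell$, there are an integer $L$ and weights $w_1,\dots,w_L\in(0,1]$ with the following property. If $\delta$ is small enough and $X_i,Y_i$, $1\le i\le L$, are $(C,\ell,\delta)$-rich, then every point of $[-1,1]$ lies within $\delta^{1/3}$ of a sum
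\[
\sum_{i=1}^Lw_ix_iy_i,\qquad x_i\in X_i,\quad y_i\in Y_i .
\]
\end{proposition}
\begin{proof}
Constants denoted by $C'$ depend only on $C$ and $\ell$.

\emph{Step 1. Fourier decay for one product.}
Let $\rho,\sigma$ satisfy (R2), put $\rho'=\rho^{[\ell]}$ and $\sigma'=\sigma^{[\ell]}$, and let $1\le\zeta\le1/\delta$. Three applications of Jensen's inequality give
\[
\Bigl|\iint e^{i\zeta xy}\,\D\rho\,\D\sigma\Bigr|^{8\ell^2}
\le\Bigl|\iint e^{i\zeta xy}\,\D\rho'\,\D\sigma\Bigr|^{4\ell}
\le\Bigl|\iint e^{i\zeta xy}\,\D\rho'\,\D\sigma'\Bigr|^{2}
\le\int|\widehat{\sigma'}(\zeta x)|^2\,\D\rho'(x).
\]
Since $\sigma'$ is supported in $[-2\ell,2\ell]$, we have $\widehat{\sigma'}=\widehat{\sigma'}*\psi$ for a fixed Schwartz function $\psi$. Hence $|\widehat{\sigma'}|^2\le C'|\widehat{\sigma'}|^2*|\psi|$. By (R2) and the bounded support of $\rho'$,
\[
\int|\psi(\zeta x-u)|\,\D\rho'(x)\le C'\zeta^{-4/5}(1+u^2/\zeta^2)^{-1}.
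\]
Also by (R2),
\[
\int\frac{|\widehat{\sigma'}(u)|^2}{1+u^2/\zeta^2}\,\D u
=\pi\zeta\iint e^{-\zeta|y-y'|}\,\D\sigma'(y)\,\D\sigma'(y')\le C'\zeta^{1/5}.
\]
The first display is therefore bounded by $C'\zeta^{-3/5}$.

\emph{Step 2. An interval of definite length.}
Put $L_0=40\ell^2$, and let $\nu$ be the law of $\sum_{i\le L_0}x_iy_i$ for independent variables with the laws in (R2). Then $|\hat\nu(\zeta)|\le C'(1+|\zeta|)^{-3}$ for $|\zeta|\le1/\delta$. Let $F_\delta$ be the Fej\'er kernel whose Fourier transform is supported in $[-1/\delta,1/\delta]$. It is a probability density with $F_\delta(z)\le\delta/z^2$.

The density $\nu*F_\delta$ has derivative bounded by $C'$, and has mass at least $1/2$ in $[-L_0-1,L_0+1]$. Hence, for some $c_0=c_0(C,\ell)\in(0,1]$, it is at least $c_0$ on an interval $I\subset[-L_0-2,L_0+2]$ of length $2c_0$. Every point of $I$ is then within $(\delta/c_0)^{1/2}<\delta^{1/3}$ of the support of $\nu$.

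\emph{Step 3. Moving the interval.}
Take $w_i=1$ for $i\le L_0$ and $w_i=c_0$ afterwards. By (R1), each further term can be chosen to vanish, or to have either sign and absolute value in $[c_0/C^2,c_0]$. Subtracting at most $\lceil(L_0+3)C^2/c_0\rceil$ such terms moves any point of $[-1,1]$ into $I$.
\end{proof}

\subsection{A flattening lemma}

Fix a positive integer $d$, and let $B$ be a multiple of $d$. Let $\mca D_j$ be the $B$-adic partition of level $j$ of a half-open interval, with $\mca D_j(x)$ the cell containing $x$. A cell of positive measure is \emph{spread} if each of its $d$ equal subintervals carries at most $10^{-6}$ of its mass. The conditional measure on a spread cell $I$ has variance at least $|I|^2/(8d^2)$.

\begin{lemma}\label{lem:flatten}
Let $B$ be sufficiently large in terms of $d$, and put $\ell=B^2$. Let $\nu$ be a probability measure on $[0,1)$ and let $i\ge1$. Let $F$ be the set of points $x$ for which at most $i/20$ of the cells $\mca D_0(x),\dots,\mca D_{i-1}(x)$ are not spread. Then, for every $z\in\R$,
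\[
\nu^{\otimes2\ell}\bigl\{x\in F^{2\ell}:\ |x_1+\dots+x_\ell-x_{\ell+1}-\dots-x_{2\ell}-z|\le B^{-i}\bigr\}\le e^{2\ell+1}B^{-4i/5}.
\]
\end{lemma}
\begin{proof}
Put $\gamma=1/20$. Let $\mca F_j$ record the level-$j$ cells of the $2\ell$ independent points. Let $M_j$ be the conditional expectation, given $\mca F_j$, of the expression inside the absolute value. Set
\[
u_j=B^jM_j/\sqrt{2\ell},\qquad\Delta_j=B^j(M_{j+1}-M_j)/\sqrt{2\ell}.
\]
Given $\mca F_j$, the variable $\Delta_j$ is a sum of $2\ell$ independent centered terms, each bounded by $(2\ell)^{-1/2}$. Moreover,
\[
|u_{j+1}|=B|u_j+\Delta_j|\ge|u_j|-|\Delta_j|+(B-1)|u_j+\Delta_j| .
\]
The inequalities of H\"older and Hoeffding give an absolute constant $C_0$ such that
\[
\E\bigl[e^{-|u_{j+1}|}\mid\mca F_j\bigr]\le C_0e^{-|u_j|}\,\E\bigl[e^{-(B-1)|u_j+\Delta_j|}\mid\mca F_j\bigr]^{1-\gamma}.
\]

Call the step $j$ \emph{good} if at least $\ell$ of the $2\ell$ cells are spread. If $B\ge4d$, the conditional variance of $\Delta_j$ is then at least $1/(32d^2)$. By the Berry--Esseen theorem, every interval of length $1/B$ has conditional probability $O_d(B^{-1}+\ell^{-1/2})=O_d(B^{-1})$. So the last expectation is $O_d(B^{-1})$ at a good step, and it is at most $1$ at any step.

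Let $N_j$ count the good steps before $j$. For large $B$, the process $e^{-|u_j|}B^{(1-\gamma)N_j-\gamma j}$ is therefore a supermartingale, with initial value at most $1$. On the event in the statement, $N_i\ge(1-2\gamma)i$ and $|u_i|\le2\ell+1$. Since $(1-\gamma)(1-2\gamma)-\gamma\ge4/5$, Markov's inequality finishes the proof.
\end{proof}

\subsection{Subsets of exponentially small measure}

Put $\varepsilon_0=10^{-12}$ and $\varepsilon_1=\varepsilon_0e^{-2/\varepsilon_0}$. A measure $\nu$ on $\R$ is \emph{$v$-concentrated at $(x,s)$} if
\[
\nu([x-ve^{-s},x+ve^{-s}])>\varepsilon_1\,\nu([x-e^{-s},x+e^{-s}]).
\]
Write $\nu_E$ for the normalized restriction of $\nu$ to $E$.

\begin{proposition}\label{prop:rich}
For every $v\in(0,1)$ there are $C$, $\ell$ and $c>0$ such that the following holds for all large $S$. Let $\nu$ be a probability measure on $\R$ and $E$ a Borel set with $\nu(E)\ge e^{-cS}$. Suppose that, for almost every $x\in E$,
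\[
\Leb\{s\in[0,S]:\ \nu\text{ is $v$-concentrated at }(x,s)\}\le\varepsilon_0S .
\]
Then $e^s(E-x)\cap[-1,1]$ is $(C,\ell,e^{-S/5})$-rich for all $(x,s)\in E\times[0,3S/4]$ outside a set of $\nu_E\otimes\Leb$ measure at most $S/1000$.
\end{proposition}
\begin{proof}
Take $d\ge1/(\varepsilon_0v)$, choose $B$ and $\ell$ by Lemma~\ref{lem:flatten}, and put $c=1/(2\log B)$ and $j_*=\lfloor S/\log B\rfloor$. Choose independently $x$ with law $\nu_E$ and uniform variables $u\in[0,\log B)$, $w\in[0,1)$ and $j\in\{0,\dots,j_*-1\}$. Let $\mca D_j$ be the $B$-adic partition of $\R$, translated by $w$ and then dilated by $e^{-u}$. Its cells have length $e^{-s}$, where $s=u+j\log B$ is uniform on $[0,j_*\log B]$. Let $\mca D_j^+$ divide each cell into $d$ equal parts.

\emph{Step 1. Nonconcentration of $\nu$.}
With probability $1-2\varepsilon_0$, the cell $\mca D_j(x)$ contains the interval of radius $\varepsilon_0e^{-s}$ about $x$. The cell $\mca D_j^+(x)$ always lies in the interval of radius $v\varepsilon_0e^{-s}$. For large $S$, the hypothesis therefore gives
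\begin{equation}\label{eq:light}
\nu(\mca D_j^+(x))\le\varepsilon_1\nu(\mca D_j(x))
\end{equation}
with probability at least $1-4\varepsilon_0$.

\emph{Step 2. Passing to $E$.}
Let $Z_j(x)$ and $Z_j^+(x)$ be the relative $\nu$-measures of $E$ in $\mca D_j(x)$ and $\mca D_j^+(x)$. If $Z,Z'$ are these functions for any partition and a refinement of it, then $\int Z/Z'\,\D\nu_E\le1$. Thus $\log(Z'/Z)$ has nonnegative integral, and its negative part has integral at most $1$. Telescoping along the trivial partition and $\mca D_0,\mca D_0^+,\mca D_1,\dots$ gives
\[
\sum_{j<j_*}\int\log(Z_j^+/Z_j)\,\D\nu_E\le-\log\nu(E)\le j_* .
\]
So the positive part of $\log(Z_j^+/Z_j)$ has expectation at most $2$, and $Z_j^+/Z_j\le e^{2/\varepsilon_0}$ with probability at least $1-\varepsilon_0$. Together with~\eqref{eq:light}, this shows that
\[
\nu_E(\mca D_j^+(x))\le\varepsilon_0\,\nu_E(\mca D_j(x))
\]
with probability at least $1-5\varepsilon_0$. In a cell that is not spread for $\nu_E$, this inequality fails on a fraction at least $10^{-6}$ of the mass. Hence $\mca D_j(x)$ is spread, except with probability $5\cdot10^{-6}$.

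\emph{Step 3. Richness.}
In a spread cell, every interval of length $e^{-s}/d$ has relative mass at most $2\cdot10^{-6}$. Therefore, except with probability $9\cdot10^{-6}$, the set $E\cap\mca D_j(x)$ has points at distance at least $e^{-s}/d$ on both sides of $x$. This gives (R1).

Let $F_j$ consist of the points $x'\in E$ such that, for every $1\le i\le j_*-j$, at most $i/20$ of the cells $\mca D_j(x'),\dots,\mca D_{j+i-1}(x')$ are not spread. The one-sided maximal inequality in the variable $j$ shows that $x\notin F_j$ with probability at most $20\cdot5\cdot10^{-6}=10^{-4}$. Thus $F_j$ has at least half of the $\nu_E$-mass of $\mca D_j(x)$, except with probability $2\cdot10^{-4}$.

In that case, restrict $\nu_E$ to $F_j\cap\mca D_j(x)$, normalize it, and push it forward by $x'\mapsto e^s(x'-x)$. By Lemma~\ref{lem:flatten}, the resulting measure satisfies (R2) down to length $B^{-(j_*-j)}$, with a constant depending only on $B$. This length is at most $e^{-S/5}$ when $s\le3S/4$ and $S$ is large. The exceptional probabilities add up to less than $10^{-3}$.
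\end{proof}

\section{Steering in the neutral direction}\label{sec:steering}

We return to the neutral measure of Section~\ref{sec:leafwise}, and put $\fp(p)=(p,e^u(p),e^s(p))$.

\subsection{Constants and good time windows}

For $\sigma=u,s$, let $\psi^\sigma(p)$ be the Lebesgue measure of the set of $t\in[-A,A]$ such that $\mu^\sigma_p$ is $v$-concentrated at $(0,t)$. By Lemma~\ref{lem:pesin}, these bounded functions tend to zero almost everywhere as $v\to0$. Fix $v$ so that both integrals are at most $\varepsilon_0\lambda/2$.

Let $C,\ell,c$ be given by Proposition~\ref{prop:rich}, and $L,w_i$ by Proposition~\ref{prop:cover}. Choose $C_1\ge e^{10\lambda}$ so that $f^{\pm m}$, and the restrictions of $Df^{\pm m}$ to unit vectors, are $C_1^m$-Lipschitz for all $m\ge1$. Put
\[
\beta=\min\{c\lambda/55,\ \lambda/20\},\qquad r_n=e^{-\beta n},\qquad
\theta_0=\lambda/\log C_1,\qquad\theta=\theta_0/3 .
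\]
A time window of length $n$ will be used at scale $r=r_n$, so that $\Ot(1)$ means at most $e^{o(n)}$.

Let $\Delta(p,n)$ be the maximum, over $0\le i\le n$, of $\log K(f^ip)$ and of
\[
\Bigl|\sum_{j<i}\phi(f^jp)-i\int\phi\,\D\mu\Bigr|,\qquad\phi\in\{\log|a|,\ \log|b|,\ \psi^u,\ \psi^s\}.
\]

\begin{lemma}\label{lem:windows}
There are a set $P$ with $\mu(P)>0$, a sequence $D_n\to\infty$, and sets $\Lambda_n$, each partitioned into finitely many \emph{classes}, such that the following hold for large $n$.
\begin{enumerate}[(i)]
\item $\Delta(p,n)=o(n)$ uniformly for $p\in P\cup\Lambda_n$.
\item Every class has measure at least $r_n^{54}$. On each class, $\fp(p)$, $\fp(f^np)$ and $\log\kappa^{(n)}(p)$ vary by at most $r_n^4$.
\item $f^mq\in\Lambda_n$ whenever $q\in P$ and $0\le m\le nD_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pesin} and the theorems of Birkhoff and Egorov, there are a set $P'$ of positive measure and a nondecreasing function $\omega_0(n)=o(n)$ with $\Delta(q,n)\le\omega_0(n)$ on $P'$. Let the integers $D_n\le n$ tend to infinity so slowly that $\omega(n):=2\omega_0(nD_n+n)$ is $o(n)$. Then $f^mq$ belongs to $\{\Delta(\cdot,n)\le\omega(n)\}$ for $q\in P'$ and $m\le nD_n$.

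On this set, the data in (ii) have thirteen parameters of size $\Ot(1)$. We can therefore partition it into at most $r_n^{-53}$ classes on which they vary by at most $r_n^4$. Discard the classes of measure less than $r_n^{54}$, and let $\Lambda_n$ be the union of the others. The points that visit a discarded class by time $n^2$ have measure at most $(n^2+1)r_n$, which is summable. Removing them from $P'$ for all large $n$ gives $P$.
\end{proof}

\subsection{Changing the height within one window}

\begin{proposition}\label{prop:window}
Let $q\in\Lambda_n$, $r=r_n$ and $\tau\approx r^2$. There are $(C,\ell,r)$-rich sets $X,Y$ with the following property. Let $d_{C^1}(g,f)\le r^4$ with $g\in\Cont^1(M,\xi)$, and let $\Gamma$ be an $r$-flat graph at $\fp(q)$ of height $t\lesssim r^2$. For every $(x,y)\in X\times Y$, the curve $g^n\Gamma$ contains a Legendrian graph at $\fp(f^nq)$ over $[-r,r]$ that satisfies~\eqref{eq:output} and has height
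\[
\kappa^{(n)}(q)\,t+\tau xy+\Ot(r^{2+\theta_0}).
\]
On the corresponding subarc of $\Gamma$, unit tangent vectors $\mathbf v$ satisfy
\begin{equation}\label{eq:regular}
|Dg^i\mathbf v|\approx e^{\lambda i},\qquad\kappa_{g^i}\approx1\qquad(0\le i\le n).
\end{equation}
\end{proposition}
\begin{proof}
Let $E$ be the class of $q$, and put $S=\lambda n$.

\emph{Step 1. The class is rich along most leaves.}
Let $p\in E$. By equivariance, $\mu^u_p$ is $v$-concentrated at $(0,s)$ exactly when $\mu^u_{f^ip}$ is $v$-concentrated at $(0,s-\log|a^{(i)}(p)|)$. The intervals $\log|a^{(i)}(p)|+[-A,A]$, $0\le i<n$, cover $[0,S-o(n)]$. So the concentrated scales in $[0,S]$ have measure at most
\[
\sum_{i<n}\psi^u(f^ip)+o(n)\le\varepsilon_0S/2+o(n).
\]

Read the conditional measure of an atom of $\mca P^u$ in the affine parameter of one of its points in $E$. Passing to the parameter of another such point shifts the scales by $o(n)$, and the atom contains an interval of radius $e^{-o(n)}$ about each of them. Thus the nonconcentration hypothesis of Proposition~\ref{prop:rich} holds. The atoms in which $E$ has conditional measure less than $r^{55}$ contain at most a fraction $r$ of $E$, and $r^{55}\ge e^{-cS}$. We apply the proposition in all other atoms.

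By Markov's inequality, for at least four fifths of the points $p'\in E$, the set
\[
X(p',s)=\{x\in[-1,1]:\ \Phi^u_{p'}(e^{-s}x)\in E\}
\]
is $(C,\ell,r)$-rich for all $s\in[0,3S/4]$ outside a set of measure $S/50$. Here we used $e^{-S/5}\le r$. Reversing time gives the same statement for
\[
Y(p',s')=\{y\in[-1,1]:\ \Phi^s_{f^np'}(e^{-s'}y)\in f^nE\}.
\]

Fix a point $p'$ with both properties. Since $\log(|a^{(n)}(p')|/\tau)=S+2\beta n+o(n)$ and $2\beta n\le S/10$, we can choose $s\in[2S/5,3S/5]$ and $s'$, both nonexceptional, with
\begin{equation}\label{eq:scales}
|a^{(n)}(p')|e^{-s-s'}=\tau .
\end{equation}
Take $Y=Y(p',s')$ and $X=\pm X(p',s)$, where the sign is that of $a^{(n)}(p')$.

\emph{Step 2. Three orbits at the switching time.}
For $x\in X(p',s)$ and $y\in Y$, define $p'',p\in E$ by
\[
p''=\Phi^u_{p'}(e^{-s}x),\qquad f^np=\Phi^s_{f^np'}(e^{-s'}y).
\]
Put $k=\lfloor(s-\beta n)/\lambda\rfloor\in[n/3,2n/3]$. Then $f^kp''=\Phi^u_{f^kp'}(x_0)$ and $f^kp=\Phi^s_{f^kp'}(y_0)$, where
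\[
x_0=a^{(k)}(p')e^{-s}x\lesssim r,\qquad y_0=\frac{e^{-s'}y}{b^{(n-k)}(f^kp')}\lesssim r .
\]
In the chart of $\fp(f^kp')$, the two leaves are Legendrian, tangent to the horizontal axes, and parametrized with $C^2$ norm $\Ot(1)$. So $f^kp$ and $f^kp''$ have the coordinates required in Lemma~\ref{lem:switch}.

We also need to compare the frames, for which we repeat the usual proof of H\"older continuity of the Oseledets splitting. Let $o,o'$ be two of the three points at time $k$, and put $m=\lfloor\beta n/\log C_1\rfloor\le n/3$. Let $e$ be a unit stable vector at $o$, and choose a unit vector $e'\in\xi_{o'}$ within $\Ot(r)$ of it. Then $|Df^me'|\lesssim e^{-\lambda m}+C_1^mr\lesssim1$. Writing $e'=c_ue^u(o')+c_se^s(o')$, we obtain
\[
|c_u\,a^{(m)}(o')|=|\D\alpha(Df^me',e^s(f^mo'))|\lesssim1,
\]
and hence $c_u\lesssim e^{-\lambda m}\approx r^{\theta_0}$. The same argument for $f^{-m}$ compares the unstable lines. Thus the three frames agree up to sign within $\Ot(r^{\theta_0})$.

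\emph{Step 3. Conformal factors.}
The orbits of $p''$ and $p'$ are $\Ot(r)$-close during $[0,k]$, and those of $p$ and $p'$ are $\Ot(r)$-close during $[k,n]$. Since $\log\kappa^{(n)}$ varies by at most $r^4$ on $E$, it follows that
\begin{equation}\label{eq:factors}
\frac{\kappa^{(k)}(p)}{\kappa^{(k)}(p')}=1+\Ot(r),\qquad
\frac{\kappa^{(n-k)}(f^kp'')}{\kappa^{(n-k)}(f^kp')}=1+\Ot(r).
\end{equation}

\emph{Step 4. Following the curve.}
Because $q,p,p''$ lie in the same class, the sequences
\[
\fp(q),\fp(fp),\dots,\fp(f^kp)\qquad\text{and}\qquad\fp(f^kp''),\dots,\fp(f^{n-1}p''),\fp(f^nq)
\]
are $r$-chains. Apply Lemma~\ref{lem:passage} to the first with $R=2|x_0|+r$. Then apply Lemma~\ref{lem:switch}, and finally Lemma~\ref{lem:passage} to the second chain with $R=r$. This gives~\eqref{eq:output} and~\eqref{eq:regular}. The final height is
\[
\kappa^{(n-k)}(f^kp'')\bigl(\kappa^{(k)}(p)\,t+x_0y_0\bigr)+\Ot(r^{2+\theta_0}).
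\]
Since $\kappa_f=ab$, we have $\kappa^{(n-k)}(f^kp')x_0y_0=a^{(n)}(p')e^{-s-s'}xy$. Equations~\eqref{eq:scales} and~\eqref{eq:factors} now give the assertion.
\end{proof}

\subsection{Contracting the height}

\begin{theorem}[Steering]\label{thm:steering}
Let $n$ be large, $r=r_n$, and $n'=\lfloor(1+\theta)n\rfloor$. Suppose that $f^{in}q\in\Lambda_n$ for $0\le i<L$, and let $g\in\Cont^1(M,\xi)$ satisfy $d_{C^1}(g,f)\le r^4$. Every $r$-admissible graph at $\fp(q)$ has a compact subarc whose image under $g^{Ln}$ is $r$-admissible at $\fp(f^{Ln}q)$ and restricts to an $r_{n'}$-admissible graph. On this subarc,~\eqref{eq:regular} holds for $0\le i\le Ln$.
\end{theorem}
\begin{proof}
For $1\le i\le L$, apply Proposition~\ref{prop:window} at $f^{(i-1)n}q$ with $\tau=w_ir^2\kappa^{(in)}(q)$. The resulting sets $X_i,Y_i$ do not depend on the curve. Starting from height $t$ and making choices $(x_i,y_i)$, we reach the height
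\[
\kappa^{(Ln)}(q)\Bigl(t+r^2\sum_{i=1}^Lw_ix_iy_i\Bigr)+\Ot(r^{2+\theta_0}).
\]
By Proposition~\ref{prop:cover}, the sum can be chosen within $r^{1/3}$ of $-t/r^2$. The height is then $\Ot(r^{2+3\theta})$, so its absolute value is at most $r^{2+2\theta}\le r_{n'}^2$. The remaining bounds follow from~\eqref{eq:output}.
\end{proof}

\section{Closing orbit segments with exponentially small errors}\label{sec:loops}

An \emph{$r$-loop of period $N$} is an $N$-periodic sequence of frames $\fp_i$ and numbers $a_i,b_i$ such that any $N+1$ consecutive frames form an $r$-chain. Its multiplier is the common multiplier of these chains. We denote the base point of $\fp_i$ by $p_i$.

\begin{proposition}\label{prop:loops}
There are $c_1\in(0,1/L]$ and $c_2>0$ with the following property. For every $\eta\in(0,1/10)$ there are arbitrarily large $N$, integers $T\in[\eta N/3,\eta N]$, and sets $P_N\subset P$ with $\mu(P_N)\ge c_2$, such that the following holds with $n=\lfloor c_1T\rfloor$ and $r=r_n$. To each $q\in P_N$ one can associate an $r$-loop of period $N$ satisfying
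\begin{enumerate}[(i)]
\item $p_i=f^iq$ for $T\le i\le N-T$;
\item $\fp_i$ is within $\Ot(r^4)$ of $\fp(f^iq)$ for $T\le i\le2T$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\eta$ is fixed, $\Ot(1)$ now means at most $e^{o(N)}$.

\emph{Step 1. Returns to a fixed set.}
Fix a large $n_0$, and put
\[
n_{j+1}=\lfloor(1+\theta)n_j\rfloor,\qquad T_j=L(n_0+\dots+n_{j-1}),\qquad D=2L/\theta .
\]
Then $T_j\le Dn_j$, and $T_{j+1}\le3T_j$ for $j\ge1$. By Lemma~\ref{lem:windows}(iii), Theorem~\ref{thm:steering} applies at $f^{T_j}q$ with window length $n_j$, for all $q\in P$ and all $j$.

For $q\in P$, the arc $\Phi^u_q([-2r_{n_0},2r_{n_0}])$ contains an $r_{n_0}$-admissible graph at $\fp(q)$, with a uniform margin in all inequalities. By separability, there is $P_0\subset P$ of positive measure on which these parametrized arcs are mutually as $C^1$-close as we wish. Thus, for all $p,q\in P_0$, the arc at $p$ contains an $r_{n_0}$-admissible graph at $\fp(q)$.

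By ergodicity, $P_N=P_0\cap f^{-N}P_0$ has measure at least $c_2:=\mu(P_0)^2/2$ for infinitely many $N$. Let $T=T_j$ be the largest term of the sequence that is at most $\eta N$, and put $c_1=\min\{1/L,1/(8D)\}$.

\emph{Step 2. A connecting orbit.}
Let $q\in P_N$. Start from the admissible graph at $\fp(q)$ contained in $W^u(f^Nq)$, and apply Theorem~\ref{thm:steering} with $g=f$ and window lengths $n_0,\dots,n_{j-1}$. We obtain a point $p$ of the initial graph such that $f^Tp$ lies on an $r_{n_j}$-admissible graph at $\fp(f^Tq)$.

Let $\mathbf v$ be a unit tangent vector to the initial graph at $p$. The point $f^Tp$ and the line of $Df^T\mathbf v$ are within $\Ot(r_{n_j}^{1/2})$ of $f^Tq$ and its unstable line. Our choice of $c_1$ gives $r_{n_j}^{1/2}\le r^4$. Since $\sum_{i<j}o(n_i)=o(N)$, equation~\eqref{eq:regular} gives
\begin{equation}\label{eq:connector}
|Df^i\mathbf v|\approx e^{\lambda i},\qquad\kappa_{f^i}(p)\approx1
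\end{equation}
for $0\le i\le T$.

In negative time, use $p\in W^u(f^Nq)$ and $\Delta(q,N)=o(N)$. For $0\le i\le T$, the point $f^{-i}p$ has affine parameter $\Ot(e^{-\lambda i})$ on $W^u(f^{N-i}q)$. So this point and the line of $Df^{-i}\mathbf v$ are within $\min\{O(1),\Ot(e^{-\lambda i})\}$ of $f^{N-i}q$ and its unstable line. These errors have sum $o(N)$, so~\eqref{eq:connector} also holds for $-T\le i\le0$. At $i=T$ the error is $\Ot(e^{-\lambda T})=\Ot(r^4)$.

\emph{Step 3. The frames.}
Define an $N$-periodic sequence of unit vectors $v_i\in\xi_{p_i}$ by
\[
(p_i,v_i)=
\begin{cases}
\bigl(f^ip,\ Df^i\mathbf v/|Df^i\mathbf v|\bigr),&|i|<T,\\
\bigl(f^iq,\ e^u(f^iq)\bigr),&T\le i\le N-T.
\end{cases}
\]
Up to errors $\Ot(r^4)$ at the two junctions, we have $fp_i=p_{i+1}$ and
\[
Df\,v_i=a_iv_{i+1},\qquad Df\,Jv_i=d_iv_{i+1}+b_iJv_{i+1},\qquad a_ib_i=\kappa_f(p_i),
\]
with bounded coefficients. By~\eqref{eq:connector} and Lemma~\ref{lem:windows}(i), the products of the $a_i$ and $b_i$ satisfy Definition~\ref{def:chain}(iii) over at most $N$ consecutive indices.

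Put $e_{1,i}=v_i$ and $e_{2,i}=Jv_i+u_iv_i$. Choose $u_{N+T}$ so that $e_{2,N+T}=e^s(f^Tq)$, and solve
\[
u_i=(b_iu_{i+1}-d_i)/a_i
\]
backward to $i=T$. Then $u_i\lesssim1$, and Definition~\ref{def:chain}(ii) holds. On $[T,N-T]$, the corresponding coordinates of $e^s(f^iq)$ satisfy the same recursion. Hence
\[
e_{2,i}-e^s(f^iq)\lesssim e^{-2\lambda(N-3T)}\le r^4\qquad(T\le i\le2T).
\]
This proves (ii). It also shows that the frames at $T$ and $N+T$ agree within $\Ot(r^4)$, so we may extend those with $T\le i<N+T$ periodically.
\end{proof}

\section{Entropy and growth of periodic orbits}\label{sec:proofs}

Let $\mu$ be a neutral ergodic measure of entropy $h>0$. Fix $\eta\in(0,1/10)$, and use the notation of Proposition~\ref{prop:loops}. Let $P'\subset P_N$ have measure at least $c_2/2$. Applying (E3) to $f^{2T}P'$ gives at least
\begin{equation}\label{eq:count}
e^{(h-\eta)(N-3T)}
\end{equation}
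points of $P'$ whose loops are pairwise \emph{separated}. By this we mean that their base points are more than $\varepsilon$ apart at some index in $[2T,N-T)$. Here $\varepsilon>0$ does not depend on $N$.

The frames of size $\Ot(1)$ can be divided into at most $r^{-25}\le e^{25\beta\eta N}$ sets of diameter $r^4$. So, at any prescribed index, we can make the frames agree within $r^4$ and still keep $e^{(h-O(\eta))N}$ separated loops. The constant in $O(\eta)$ depends only on $f$ and $\mu$.

\subsection{Lower semicontinuity}

\begin{proof}[Proof of Theorem~\ref{thm:continuity}]
By the variational principle, it suffices to prove $\liminf_{g\to f}\htop(g)\ge h_\mu(f)$ for every ergodic measure $\mu$ of positive entropy. For hyperbolic $\mu$ this follows from (E1). By Lemma~\ref{lem:exponents}, we may therefore assume that $\mu$ is neutral.

Fix one large $N$. Choose a set $\Sigma\subset P_N$ of at least $e^{(h-O(\eta))N}$ points with separated loops, such that the frames $\fp(f^Tq)$, $q\in\Sigma$, agree within $r^4$. Let $g\in\Cont^1(M,\xi)$ satisfy $d_{C^1}(g,f)\le r^4$.

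Take $q,q'\in\Sigma$ and an $r$-admissible graph $\Gamma$ at $\fp(f^Tq)$. We have $T+Ln\le2T\le nD_n$ for large $N$. So Theorem~\ref{thm:steering} gives an $r$-admissible graph in $g^{Ln}\Gamma$ at $\fp(f^{T+Ln}q)$, whose height has absolute value at most $r_{n'}^2\lesssim r^{2+2\theta}$.

Next apply Lemma~\ref{lem:passage} to the loop of $q$ between the indices $T+Ln$ and $N+T$, with its end frames replaced by $\fp(f^{T+Ln}q)$ and $\fp(f^Tq')$. The final height is $\Ot(r^{2+2\theta})$. Thus $\Gamma$ has a compact subarc whose image under $g^N$ is $r$-admissible at $\fp(f^Tq')$. Its $i$th iterate is within $r^{1/2}$ of the point $p_{T+i}$ of the loop of $q$, for $T\le i\le N$.

This step can be repeated along any sequence in $\Sigma$. Distinct words of length $k$ give $(kN,\varepsilon/2)$-separated orbits of $g$. Therefore
\[
\htop(g)\ge\frac1N\log\#\Sigma\ge h-O(\eta).
\]
Since $\eta$ is arbitrary, this proves the first assertion. Continuity follows from (E2).
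\end{proof}

\subsection{Creation of horseshoes}

\begin{proof}[Proof of Theorem~\ref{thm:horseshoe}]
By (E1), we may again assume that $\mu$ is neutral, and it suffices to obtain entropy $h-O(\eta)$ for arbitrarily small $\eta$. Choose $k$ so that $\mca V$ contains all smooth contactomorphisms in some $C^k$ ball about $f$. We may take $\mca W$ open. Shrinking $P$ before applying Proposition~\ref{prop:loops}, we may also assume that empirical measures converge to $\mu$ uniformly on $P$.

\emph{Step 1. An isolated point on each loop.}
Put $\varrho=r^{1/(10k+10)}$, which is exponentially small in $N$. By~\eqref{eq:no-return} and Markov's inequality, there is $P'\subset P_N$ of measure at least $c_2/2$ with the following property. For $q\in P'$, all but $N/10$ of the points $f^iq$, $T\le i\le N-T$, are more than $2\varrho$ away from every other point of this segment. Each of the remaining $2T-1$ points of the loop is within $\varrho$ of at most one of these isolated points. Since $4T+N/10<N$, some $p_{i_0}$ is more than $\varrho$ away from all the other $N-1$ points of the loop.

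Starting from~\eqref{eq:count}, select $e^{(h-O(\eta))N}$ separated loops with the same index $i_0$ and with frames $\fp_{i_0}$ agreeing within $r^4$. Let $\fp$ be one of these frames. We may also require that the multipliers be all at most $1$ or all at least $1$. Reversing a loop and replacing $(e_1,e_2)$ by $(e_2,-e_1)$ gives a loop for $f^{-1}$ with the inverse multiplier. Since the theorem is invariant under inversion, we assume that all multipliers are at most $1$.

\emph{Step 2. A local contact contraction.}
Put $\epsilon=r^{1/4}$. In the chart $\Theta_\fp$, cut off the contact Hamiltonian $-\epsilon z$ between the Euclidean balls of radii $2\varrho^2$ and $3\varrho^2$. Its time-one map $\Psi$ satisfies
\[
\Psi(x,y,z)=(x,e^{-\epsilon}y,e^{-\epsilon}z)
\]
on the ball of radius $\varrho^2$, which contains all $r$-admissible graphs. Extend $\Psi$ to $M$ by the identity. Then
\[
d_{C^k}(\Psi,\mathrm{id})\lesssim\epsilon\varrho^{-2k-2}=r^{1/20}.
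\]
Hence $g=f\circ\Psi$ belongs to $\mca V$ for large $N$.

Let $\Gamma$ be $r$-admissible at $\fp$, with height $t$. Then $\Psi\Gamma$ is $r$-flat, with height $e^{-\epsilon}t$. Apply Lemma~\ref{lem:passage} for the map $f$ along any selected loop, starting and ending at $\fp$. By Step~1, the intermediate iterates of the resulting subarc avoid the support of $\Psi$. So $g^N=f^N\circ\Psi$ on the corresponding subarc of $\Gamma$. The final height has absolute value at most
\[
e^{-\epsilon}r^2+\Ot(r^{5/2})\le r^2,
\]
so the image is again $r$-admissible. On this subarc we also have
\begin{equation}\label{eq:negative}
\log\kappa_{g^N}\le-\epsilon+\Ot(r^{0.9})\le-\epsilon/2 .
\end{equation}

\emph{Step 3. A hyperbolic measure.}
Let $\Omega_0$ be the compact set of points that satisfy $\log\kappa_{g^N}\le-\epsilon/2$ and whose first $N$ iterates under $g$ follow one of the selected loops within $r^{1/2}$. Put $\Omega=\bigcap_{j\ge0}g^{-jN}\Omega_0$. By Step~2 and the intersection of nested compact arcs, every infinite sequence of selected loops is followed by a point of $\Omega$.

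The variational principle gives an ergodic measure for $g^N|_\Omega$ of entropy at least $(h-O(\eta))N$. Averaging its first $N$ images under $g$ gives a $g$-ergodic measure $\nu$ with
\[
h_\nu(g)\ge h-O(\eta)>0,\qquad\int\log\kappa_g\,\D\nu\le-\frac{\epsilon}{2N}<0 .
\]
By Lemma~\ref{lem:exponents}, $\nu$ is hyperbolic. Apart from a fraction $2\eta$ of the indices, each loop is the orbit segment of a point of $P$. Hence $\nu\in\mca W$ when $\eta$ is small and $N$ is large. Applying (E1) to $(g,\nu)$ completes the proof.
\end{proof}

\subsection{The Baire argument}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The space $\Cont^\infty(M,\xi)$ is closed in the group of smooth diffeomorphisms, and hence is a Baire space. By (E1), $h_{\rm hyp}$ is lower semicontinuous. Together with (E2), this shows that
\[
\mca G_j=\{f:\ h_{\rm hyp}(f)>\htop(f)-1/j\}
\]
is open. It contains all maps of zero entropy. If $\htop(f)>0$, then Theorem~\ref{thm:horseshoe} and the variational principle give maps $g$ arbitrarily close to $f$ with $h_{\rm hyp}(g)>\htop(f)-1/(2j)$. By (E2), those close enough to $f$ lie in $\mca G_j$. So $\mca G_j$ is dense, and we take $\mca R=\bigcap_j\mca G_j$. The bound on $O_n$ follows from (E1).
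\end{proof}

\subsection{Minimality and unique ergodicity}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Take an ergodic measure $\mu$ of entropy $h>0$. If it is hyperbolic, both conclusions follow from (E1), so assume that it is neutral. By (E3), fix $\varepsilon>0$ such that, for large $m$, every set of measure at least $1/2$ contains $e^{hm/2}$ points that are $(m,\varepsilon)$-separated. Cover $M$ by $C_\varepsilon$ sets of diameter less than $\varepsilon/2$, and take $\eta$ with $\eta\log C_\varepsilon<h/2$.

In the proof of Theorem~\ref{thm:continuity}, take $g=f$ and repeat a single loop forever. We obtain a point $p$ such that $d(f^ip,p_{T+i})\le r^{1/2}$ for all $i\ge0$ outside $T$ residue classes modulo $N$. The closure of its forward orbit contains at most $NC_\varepsilon^T$ points that are $(N,\varepsilon)$-separated. This is less than $e^{hN/2}$ for large $N$. So the forward orbit is not dense, and $f$ is not minimal.

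Let $U$ be the closed $r^{1/2}$-neighborhood of the base points of the loop. Every limit of the empirical measures of $p$ gives $U$ mass at least $9/10$. For $m=\lfloor\beta n/(3\log C_1)\rfloor$, however, $U$ contains at most $N$ points that are $(m,\varepsilon)$-separated. Since $m$ is comparable to $N$, this forces $\mu(U)<1/2$ for large $N$. Thus $f$ has an invariant probability measure different from $\mu$.
\end{proof}

\end{document}
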